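# Rigorous determination of the order of the phase transition in a planar ferromagnet with biquadratic exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical XY ferromagnet with bilinear exchange $J_1$ and biquadratic exchange $J_2$ is studied by rigorous methods. We prove that it has a single, second-order ordering transition whenever $J_1/J_2$ exceeds the connective constant of the lattice. This covers $J_1/J_2\ge7$ on the stacked triangular lattice and $J_1/J_2\ge5$ on the simple cubic lattice. There is no latent heat, and the dipole and quadrupole order parameters are continuous at all temperatures. The proof rests on a concavity property of the free energy, obtained from Lorentzian polynomials, which survives small many-spin perturbations of either sign. On hypercubic lattices of high dimension, a first-order transition is shown to occur for $2/5\le J_1/J_2<1$.

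*PACS codes:* 75.10.Hk; 75.30.Kz; 05.50.+q.

*Keywords:* Planar ferromagnet; Biquadratic exchange; Order of phase transition; Quadrupole ordering; Lorentzian polynomials.

## 1. Introduction

Biquadratic exchange couples the quadrupole moments of neighbouring spins, and it can change both the number and the order of the transitions of a magnet. For planar spins the problem was first treated by mean-field theory and series expansions [1]. Žukovič, Idogaki and Takeda [2] simulated the model on the stacked triangular lattice (STL). They reported one second-order transition for $J_1/J_2\gtrsim0.55$, a first-order transition down to $J_1/J_2\simeq0.33$, and separate dipole and quadrupole transitions below that.

Rigorous work has concentrated on the existence of the phases. Dipole and quadrupole long-range order were established by Tanaka and Idogaki [3] and by Campbell and Chayes [4]. A nematic region is also obtained by Pfister [5] and, in two dimensions, by Plaga [6]. These results do not determine the order of a transition. Continuity of the magnetization in three dimensions is known for the Ising model [7], but Ref. [8] lists it as open even for the ordinary XY model. It cannot follow from ferromagnetic inequalities and reflection positivity alone, since some rotator models with both properties have first-order transitions [9].

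In this paper we prove that the transition of the model of Ref. [2] is single and of second order on an explicit range of $J_1/J_2$. To our knowledge no such result was available for any $J_2>0$. Our main tool is the theory of Lorentzian polynomials of Brändén and Huh [10], which has previously been used to count integer flows [11]. It shows that $\ln Z$ is concave in the square of the magnetic field. The key new step is that this concavity persists under small perturbations in a dense set of directions, which forbids coexistence of phases with different magnetization. As in Ref. [7], an infrared bound completes the proof. Finally, an application of a theorem of Biskup and Chayes [12] shows that in high dimensions the order does change as the ratio is lowered.

## 2. Model and analytical technique

We consider

$$H=-J_1\sum_{\langle x,y\rangle}\mathbf S_x\cdot\mathbf S_y-J_2\sum_{\langle x,y\rangle}(\mathbf S_x\cdot\mathbf S_y)^2,\qquad J_1,J_2>0,\tag{1}$$

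with $\mathbf S_x=(\cos\theta_x,\sin\theta_x)$. The lattice is either $\mathbb Z^d$, $d\ge3$, or the STL. The latter is labelled by $\mathbb Z^3$, with bond vectors $\pm e_1,\pm e_2,\pm(e_1-e_2),\pm e_3$. Put

$$K=1/k_BT,\quad r=J_1/J_2,\quad a=KJ_1,\quad b=KJ_2/2,\quad A=a/2=rb,\quad u_x=e^{i\theta_x}.$$

Up to a constant factor, a bond has weight

$$w(\theta)=e^{a\cos\theta+b\cos2\theta}=\sum_{n\in\mathbb Z}c_ne^{in\theta}.\tag{2}$$

Let $\sigma_R$ count the $R$-step self-avoiding walks from the origin, and let $\mu=\lim\sigma_R^{1/R}$ be the connective constant. Every bond lies on a square, so $\mu^3\le(z-1)^3-1$, where $z$ is the coordination number. Thus $\mu<7$ on the STL and $\mu<2d-1$ on $\mathbb Z^d$.

**States and order parameters.** In a finite region $\Lambda$ we use the free boundary condition ($0$) or the aligned one ($+$), in which $\theta=0$ outside $\Lambda$. For a finitely supported integer vector $\alpha$ let $F^{0}_\Lambda(\alpha)$ and $F^{+}_\Lambda(\alpha)$ be the corresponding averages of $\cos(\alpha\cdot\theta)$. We call $\alpha$ *neutral* if $\sum_x\alpha_x=0$, and write $\delta_x$ for the unit vector at $x$.

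By Ginibre's inequalities [13], these averages are nonnegative and nondecreasing in every ferromagnetic cosine coupling. Hence $F^0_\Lambda\uparrow F^0$ and $F^+_\Lambda\downarrow F^+$, the limits define translation-invariant Gibbs states, and

$$D(\alpha)=F^+(\alpha)-F^0(\alpha)\in[0,1].$$

As functions of $K$, $F^0$ is lower and $F^+$ is upper semicontinuous. The dipole and quadrupole order parameters are

$$m=F^+(\delta_0),\qquad q=F^+(2\delta_0).$$

Both are nondecreasing in $K$. As $|x|\to\infty$,

$$F^+(\delta_0-\delta_x)\to m^2,\qquad F^+(2\delta_0-2\delta_x)\to q^2.\tag{3}$$

Indeed, aligning all spins outside two large boxes gives $\limsup F^+(n\delta_0\pm n\delta_x)\le F^+(n\delta_0)^2$. By Ginibre's inequality, the sum over the two signs is at least $2F^+(n\delta_0)^2$.

Let $\Pi=\lim|\Lambda|^{-1}\ln Z_\Lambda$ be the pressure. We use the following standard fact (Ref. [14], Chapter 16).

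**(T)** The one-sided derivative of the pressure along a periodic, continuous, finite-range perturbation is the maximum of the mean density of that perturbation over the Gibbs states with the same period.

The first lemma uses the duplicated variables of Refs. [13, 15]. Arguments of this kind appear in Refs. [5, 15], and the last inequality has an analogue for lattice Gaussians [16].

**Lemma 1.** *For all $\alpha$ and $\eta$,*

$$\big|D(\alpha+\eta)F^+(\eta)-D(\eta)F^+(\alpha+\eta)\big|\le\sqrt{D(\alpha)}.\tag{4}$$

*Moreover, $q\ge m^4$.*

*Proof.* In finite volume take independent configurations $\theta$ (aligned) and $\theta'$ (free). Substitute $\theta=\phi-\psi$, $\theta'=\phi+\psi$, which preserves Haar measure. A term with couplings $J\ge J'\ge0$ in the two systems becomes

$$(J+J')\cos(\gamma\cdot\phi)\cos(\gamma\cdot\psi)+(J-J')\sin(\gamma\cdot\phi)\sin(\gamma\cdot\psi).$$

Expanding the exponential shows that $\mathcal B(f,g)=\langle f(\phi)g(\psi)\rangle$ is a symmetric positive semidefinite form. With $\mathrm s_\alpha(\phi)=\sin(\alpha\cdot\phi)$,

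$$2\mathcal B(\mathrm s_\alpha,\mathrm s_{\alpha+2\eta})=F^+(\alpha+\eta)F^0(\eta)-F^0(\alpha+\eta)F^+(\eta).$$

The modulus of this expression is the left side of (4). By the Schwarz inequality it is at most $\sqrt{D(\alpha)D(\alpha+2\eta)}$.

Now take both systems aligned and $f=\cos2\phi_0$. Then $\mathcal B(f,1)=m^2$, $\mathcal B(f,f)=q$ and $\mathcal B(1,1)=1$, so $m^4\le q$. Both inequalities pass to infinite volume. ∎

**Fourier coefficients.** The log-concavity of the sequence $p_n$ below is a case of a theorem of Bender and Canfield [17]. We include the short proof.

**Lemma 2.** *Let $A>0$ and $b\ge0$. Then $0<c_{n+1}\le\tau c_n$ for $n\ge0$, where $\tau=\max(A,b/A)$. If $b\le A^2$, then $c_n^2>c_{n-1}c_{n+1}$ for every $n$.*

*Proof.* Write $e^{Au+bu^2/2}=\sum p_nu^n$, with $p_n=0$ for $n<0$. Then $c_n=c_{-n}=\sum_kp_kp_{k+n}$ and $np_n=Ap_{n-1}+bp_{n-2}$. For $\rho_n=p_n/p_{n-1}$ and $s_n=n\rho_n$ this gives

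$$\rho_1=s_1=A,\qquad s_{n+1}=A+\frac b{\rho_n},\qquad\rho_{n+1}=\frac{A+nb/s_n}{n+1}.$$

Since $s_n\ge A$, we have $\rho_n\le\tau$, which proves the first claim.

Let $b\le A^2$, so that $b/s_n\le A$. Then $\rho_n\le\rho_{n-1}$ implies $s_{n+1}\ge s_n$, and $s_n\ge s_{n-1}$ implies $\rho_{n+1}\le\rho_n$. Both hypotheses hold for $n=2$, so $\rho_n$ is nonincreasing. It tends to zero because the series is entire.

Hence $\Delta_{k,l}=p_{k+1}p_l-p_kp_{l+1}$ is nonnegative for $k<l$, and positive for fixed $k\ge0$ and large $l$. The Cauchy–Binet formula gives

$$c_n^2-c_{n-1}c_{n+1}=\sum_{k<l}\Delta_{k,l}\Delta_{k+n,l+n}>0.\qquad∎$$

**Lorentzian weights.** Let $\mathcal L$ be the class of Laurent polynomials $f=\sum f_\alpha u^\alpha$, homogeneous of degree zero and with nonnegative coefficients, which satisfy two conditions.

1. The support is M-convex. That is, if $\alpha,\alpha'$ lie in it and $\alpha_x>\alpha'_x$, then $\alpha-\delta_x+\delta_y$ lies in it for some $y$ with $\alpha_y<\alpha'_y$.
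2. For every integer vector $\gamma$, the matrix $(f_{\gamma+\delta_x+\delta_y})_{x,y}$ has at most one positive eigenvalue.

Let $\mathcal N$ be the linear map $u^\alpha\mapsto u^\alpha/\alpha!$. By Theorem 2.25 of Ref. [10], the two conditions say that $\mathcal N(u^\omega f)$ is Lorentzian whenever all components of $\omega$ are large. Corollary 3.8 of Ref. [10] states that $\mathcal N(fg)$ is Lorentzian whenever $\mathcal N(f)$ and $\mathcal N(g)$ are. Therefore *$\mathcal L$ is closed under multiplication.*

Call a positive function of finitely many angles *admissible* if it is a uniform limit of members of $\mathcal L$. Products of admissible functions are admissible, and their Fourier coefficients are real and satisfy condition 2.

By Lemma 2, the truncation $\sum_{|n|\le N}c_n(u_x/u_y)^n$ belongs to $\mathcal L$ when $b\le A^2$. In that range $w(\theta_x-\theta_y)$ is admissible. So is $e^{h\cos(\theta_x-\theta_y)}$ for any $h\ge0$. We represent fields and aligned boundaries by bonds to an additional spin $\mathrm g$, and use rotation invariance to set $\theta_{\mathrm g}=0$.

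**Lemma 3.** *Let $X=\sum_{x\in\Lambda}\xi_xu_x$ with $\xi_x\ge0$.*

*(i) For an admissible weight on $\Lambda\cup\{\mathrm g\}$,*

$$\langle X^2\rangle\le\langle X\rangle^2.\tag{5}$$

*(ii) For an admissible weight $W$ on $\Lambda$, the logarithm of $Z(h)=\int We^{h\operatorname{Re}X}d\theta$ is concave in $h^2$.*

*Proof.* Condition 2 with $\gamma=-2\delta_{\mathrm g}$ says that the real matrix $(\langle u_xu_y\rangle)$, indexed by $\Lambda\cup\{\mathrm g\}$, has at most one positive eigenvalue. It is therefore not positive definite on the span of $\delta_{\mathrm g}$ and $\xi$. Since its $\mathrm{gg}$ entry is $1$, we obtain (5).

For (ii) write $X=Y+iY'$. Then (5) reads $\langle Y^2\rangle-\langle Y\rangle^2\le\langle Y'^2\rangle$. Integration by parts with respect to a common rotation of the spins in $\Lambda$ gives $h\langle Y'^2\rangle=\langle Y\rangle$. Hence $(\ln Z)''\le(\ln Z)'/h$ for $h>0$, which is the stated concavity. ∎

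In particular, $q\le m^2$ when $b\le A^2$. For $J_2=0$, inequalities related to (5) are known [15, 18].

The next lemma allows many-spin perturbations of either sign.

**Lemma 4.** *Let $b\le A^2$, and let $P=\prod_{j=1}^{\ell}w(\theta_j-\theta_{j-1})$ be the weight of a self-avoiding path with sites $0,\dots,\ell$. Let $U$ be a finite real linear combination of functions $\cos(\alpha\cdot\theta)$, with $\alpha$ neutral and supported on the path. Then $P+\varepsilon U$ is admissible for all sufficiently small $|\varepsilon|$.*

*Proof.* The coefficient of a neutral $\alpha$ in $P$ is $\prod_jc_{n_j}$, where $n_j=\sum_{i\ge j}\alpha_i$. Let $P_N\in\mathcal L$ be the truncation to $|n_j|\le N$.

Adding $\varepsilon U$ changes finitely many coefficients, and hence finitely many of the matrices in condition 2. For large $N$, the entries of these matrices do not depend on $N$. The changed coefficients stay positive for small $\varepsilon$, so the support is unchanged. It remains to show that each of these matrices is nonsingular at $\varepsilon=0$, with exactly one positive eigenvalue.

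Fix $\gamma$ with $\sum_i\gamma_i=-2$, and now put $n_j=\sum_{i\ge j}\gamma_i$. The $(i,k)$ entry of the matrix is $C\,d_id_k\lambda_{\min(i,k)}$, where

$$C=\prod_{j=1}^{\ell}c_{n_j},\qquad d_i=\prod_{j=1}^{i}\frac{c_{n_j+1}}{c_{n_j}},\qquad\lambda_i=\prod_{j=1}^{i}\frac{c_{n_j}c_{n_j+2}}{c_{n_j+1}^2}.$$

By Lemma 2, $1=\lambda_0>\lambda_1>\dots>\lambda_\ell$. The identity

$$\sum_{i,k}\lambda_{\min(i,k)}y_iy_k=\Big(\sum_{i\ge0}y_i\Big)^2-\sum_{j=1}^{\ell}(\lambda_{j-1}-\lambda_j)\Big(\sum_{i\ge j}y_i\Big)^2$$

exhibits one positive and $\ell$ negative squares of independent linear forms. This signature is stable under small perturbations. Thus $P_N+\varepsilon U\in\mathcal L$ on an interval of $\varepsilon$ independent of large $N$. Let $N\to\infty$, noting that $P+\varepsilon U>0$ for small $\varepsilon$. ∎

## 3. Order of the transition and phase diagram

We begin with dominant bilinear exchange.

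**Theorem 1.** *Consider the model (1) on the STL or on $\mathbb Z^d$, $d\ge3$.*

*(a) For any $J_1,J_2>0$ and $0<k_BT<J_1^2/2J_2$, the free energy is continuously differentiable in $T$, the parameters $m$ and $q$ are continuous in $T$, and $m^4\le q\le m^2$.*

*(b) If $J_1/J_2>\mu$, these statements hold for all $T>0$. There is then a temperature $T_c\in(0,\infty)$ such that $m,q>0$ for $T<T_c$ and $m=q=0$ for $T\ge T_c$.*

Call $K$ *regular* if $D(\delta_x-\delta_y)=0$ on every bond. We first show that regularity implies continuity. We then prove regularity in two overlapping temperature ranges.

### Regularity and continuity

**Proposition 1.** *$K$ is regular if and only if $\Pi$ is differentiable at $K$. At a regular point $m$ and $q$ are continuous. Moreover, $m>0$ for large $K$.*

*Proof.* If $\Pi$ is differentiable, the free and aligned states have the same energy by (T). Since $D\ge0$, the point is regular. By convexity of $\Pi$, all but countably many $K$ are therefore regular.

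Let $K$ be regular. For a bond vector $\eta=\delta_x-\delta_y$ we have $F^+(\eta)\ge c_1/c_0>0$. By (4), $D(\alpha)=0$ then implies $D(\alpha+\eta)=0$. Hence $D$ vanishes on all neutral vectors. By semicontinuity, all neutral correlations of both states are continuous at $K$. Since $-\Pi$ is an integral of the energy density of the free state, it is differentiable at $K$.

Next we derive an infrared bound by the method of Ref. [19], treating one direction at a time so as to include the STL. Embed the lattice in Euclidean space in the usual way, with bonds of unit length, and fix $v=e_j$. The perpendicular bisector of any bond parallel to $v$ is a mirror plane. All bonds crossing it are parallel to $v$ and are bisected. For $v$ in a triangular layer, this holds because the sites and mirrors lie at $x\cdot v\in\frac12\mathbb Z$, while the other bonds change $x\cdot v$ by at most $\frac12$.

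Keep the sites within distance $L$ of the axis $\mathbb Rv$, and identify $x$ with $x+2Lv$. On each bond $(x,x+v)$ of this cylinder write the bilinear factor as $\exp(-\frac a2|\mathbf S_{x+v}-\mathbf S_x+\mathbf g_x|^2)$, and call the partition function $Z(\mathbf g)$. Reflection positivity gives $Z(\mathbf g)^2\le Z(\mathbf g^+)Z(\mathbf g^-)$. Here $\mathbf g^\pm$ are the reflections of the two halves of $\mathbf g$, set to zero on the bisected bonds.

A maximizer of $Z$ with the fewest nonzero entries must then vanish. Otherwise, reflecting through one of its nonzero entries would give a maximizer with fewer. Expanding $Z(\mathbf g)\le Z(0)$ to second order yields

$$\Big\langle\Big(\sum_x\mathbf g_x\cdot(\mathbf S_{x+v}-\mathbf S_x)\Big)^2\Big\rangle\le\frac1a\sum_x|\mathbf g_x|^2.$$

By Ginibre's inequalities, the correlations of a large cylinder lie between $F^0_\Lambda$ and $F^+_\Lambda$. At a regular point, the neutral ones thus converge to the same limit for every $j$. Let $\varrho$ be the spectral measure of $F^+(\delta_0-\delta_x)$. We obtain $(1-\cos k_j)\varrho(dk)\le a^{-1}dk/(2\pi)^d$ for all $j$, and $\varrho(\{0\})=m^2$ by (3).

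For a cube $B$ of side $R$, put $M_B=|B|^{-1}\sum_{x\in B}u_x$ and $\chi_B(k)=|B|^{-1}\sum_{x\in B}e^{ik\cdot x}$. Then

$$0\le\langle|M_B|^2\rangle^+-m^2\le\frac da\int_{[-\pi,\pi]^d}\frac{|\chi_B(k)|^2}{\sum_j(1-\cos k_j)}\frac{dk}{(2\pi)^d}.\tag{6}$$

For $d\ge3$ the integral is finite and tends to zero as $R\to\infty$. On the set of regular points, $m^2$ is therefore a locally uniform limit of continuous functions. This set is dense and $m$ is monotone, so $m$ is continuous at each regular point.

The same argument applies to $q$, with $(\cos2\theta_x,\sin2\theta_x)$ and $b$ in place of $\mathbf S_x$ and $a$. Finally, (6) with $R=1$ gives $m>0$ for large $K$. ∎

### The range $b<A^2$

**Proposition 2.** *If $b\le A^2$, every translation-invariant Gibbs state $\nu$ satisfies $\nu(|M_B|^2)\to m^2$ as $R\to\infty$.*

*Proof.* Tile the lattice by translates of $B$. Let $V$ be a continuous function of the spins in $B$, invariant under common rotations and under $\theta\to-\theta$. For $\zeta\ge0$, add $\varepsilon(V+\zeta\operatorname{Re}M_B)$ to $-KH$ in every tile. By (T), the right derivative at $\varepsilon=0$ of the pressure per tile is

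$$\Phi_V(\zeta)=\max_\nu\ \nu(V+\zeta\operatorname{Re}M_B),\tag{7}$$

where $\nu$ runs over the Gibbs states of (1) with the period of the tiling.

We claim that $\Phi_V$ is concave in $\zeta^2$. Choose a path that visits each site of $B$ once, and suppose first that $V=U/P$ in the notation of Lemma 4. Replacing $e^{\varepsilon V}$ by $1+\varepsilon V$ changes the pressure by $O(\varepsilon^2)$. After this replacement, the zero-field weight is a product of bond weights and one factor $P+\varepsilon U$ per tile. It is admissible for small $\varepsilon$, independently of the volume. Lemma 3(ii) with $h=\varepsilon\zeta/|B|$ gives concavity in $\zeta^2$, which survives the infinite-volume limit and the limit $\varepsilon\downarrow0$.

For general $V$, approximate $VP$ uniformly by its Fejér means $U$. Since $|\Phi_V-\Phi_{V'}|\le\|V-V'\|_\infty$, the claim follows.

Now choose $V=-|M_B|$, so that $\Phi_V(1)\le0$. Let $\nu_1,\nu_2$ be ergodic translation-invariant Gibbs states, rotated so that $m_i=\nu_i(u_0)\ge0$. By the ergodic theorem, $\nu_i(|M_B|)\to m_i$. For $0<t<1$, concavity and (7) give

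$$0\ge\Phi_V(\sqrt{1+t})+\Phi_V(\sqrt{1-t})\ge(\sqrt{1+t}-1)m_1+(\sqrt{1-t}-1)m_2-o(1)$$

as $R\to\infty$. Take this limit, divide by $t$ and let $t\to0$. We find $m_1\le m_2$, and by symmetry $m_1=m_2$.

By ergodic decomposition, $\lim\nu(|M_B|^2)$ is thus the same for all translation-invariant Gibbs states. For the aligned state it equals $m^2$, by (3). ∎

**Proposition 3.** *Every point with $b<A^2$ is regular.*

*Proof for $m>0$.* Applying Proposition 2 to the free and aligned states gives

$$|B|^{-2}\sum_{x,y\in B}D(\delta_y-\delta_x)\to0.$$

For a bond direction $v$, use (4) with $\alpha=\delta_y-\delta_x$ and $\eta=\delta_{y+v}-\delta_y$:

$$D(\delta_v-\delta_0)\,F^+(\delta_{y+v}-\delta_x)\le D(\delta_{y+v}-\delta_x)+\sqrt{D(\delta_y-\delta_x)}.$$

Average over $x,y\in B$ and let $R\to\infty$. By (3), this gives $m^2D(\delta_v-\delta_0)=0$.

*Proof for $m=0$.* Here we imitate a change of the coupling $a$ by a dilute field, keeping $b$ fixed. Place on each bond $e=\langle x,y\rangle$ of a free box $\Lambda$ an independent Poisson number of marks with mean $\lambda$. Each mark multiplies the weight by $e^{hY_e}$, where $Y_e=\cos\theta_x+\cos\theta_y$ and $0\le h\le1$.

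Let $\Pi_\Lambda(a',\lambda,h)=|\Lambda|^{-1}\mathbb E\ln Z$, where $a'$ is the bilinear coupling and $\mathbb E$ averages over the marks. For $a'$ near $a$, this function is concave in $h^2$ by Lemma 3.

With $X_e=u_x+u_y$ we have

$$Y_e^2=1+\cos(\theta_x-\theta_y)+\tfrac12\operatorname{Re}X_e^2.$$

Ginibre's inequality and (5) give $0\le\langle X_e^2\rangle\le\langle Y_e\rangle^2\le2\langle Y_e\rangle$. Hence, with absolute constants,

$$\ln\langle e^{hY_e}\rangle=\frac{h^2}2\big(1+\langle\cos(\theta_x-\theta_y)\rangle\big)+O(\langle Y_e\rangle+h^3).\tag{8}$$

Let $\omega(\lambda)$ be the supremum of $\mathbb E\langle Y_e\rangle$ over all boxes, bonds, $h\le1$, intensities at most $\lambda$, and $|a'-a|\le\lambda$. Then $\omega(\lambda)\to0$ as $\lambda\to0$. Indeed, a fixed cube around $x$ meets no mark with probability tending to one. In that event $\langle\cos\theta_x\rangle$ is at most its value in the aligned cube at coupling $a+\lambda$. This value tends to $m=0$ when first $\lambda\to0$ and then the cube grows.

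The derivative in $t\in[0,1]$ of $\Pi_\Lambda\big(a_0+(1-t)\lambda h^2/2,\ t\lambda,\ h\big)$ equals

$$\frac\lambda{|\Lambda|}\sum_e\mathbb E\Big[\ln\langle e^{hY_e}\rangle-\frac{h^2}2\langle\cos(\theta_x-\theta_y)\rangle\Big].$$

Fix $0<s\le\frac12$, and take $a_0=a-\lambda s/2$ and $h^2\in\{0,s,2s\}$. Integrating in $t$ and using (8), we obtain

$$\Pi_\Lambda(a_0,\lambda,h)=\Pi_\Lambda(a_0+\lambda h^2/2,0,0)+\frac{\lambda h^2}2\frac{N_\Lambda}{|\Lambda|}+O\big(\lambda\,\omega(\lambda)+\lambda s^{3/2}\big),$$

where $N_\Lambda$ is the number of bonds. The second difference of the left side over the three values of $h^2$ is nonpositive, and the term linear in $h^2$ cancels. In infinite volume this gives

$$\Pi(a+\lambda s/2)+\Pi(a-\lambda s/2)-2\Pi(a)\le C\lambda\big(\omega(\lambda)+s^{3/2}\big).$$

Divide by $\lambda s/2$, let $\lambda\to0$, and then let $s\to0$. The left and right derivatives of the convex function $\Pi(a)$ coincide. By (T), the free and aligned states have the same bilinear energy. Since $D\ge0$, the point is regular. ∎

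### High temperatures

**Proposition 4.** *If $\mu\tau<1$, where $\tau=\max(A,b/A)$, then $m=q=0$ and the point is regular.*

*Proof.* Let $\alpha$ be $\delta_0$, $2\delta_0$, or $\delta_0-\delta_v$ for a bond direction $v$. By (2), $Z^+_\Lambda F^+_\Lambda(\alpha)$ is the sum of $\prod_ec_{n_e}$ over integer flows $n$ with net outflow $\alpha_x$ at each $x\in\Lambda$. Fix $R$ and take $\Lambda$ large.

Suppose that the flow is positive along an $R$-step self-avoiding path from the origin. Subtract one unit along this path. For a fixed path the map is injective, and by Lemma 2 the old weight is at most $\tau^R$ times the new one. All correlations are at most one, so these flows contribute at most $\sigma_R\tau^R$ to $F^+_\Lambda(\alpha)$.

For any other flow, the set $S$ reached from the origin along positive flow lies within $R-1$ steps of the origin. No positive flow leaves $S$, while its net outflow $\sum_{x\in S}\alpha_x$ is nonnegative. Thus all bonds leaving $S$ carry zero flow, and $S$ contains the support of $\alpha$. These flows contribute

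$$\sum_S\kappa(S)\,Z^+_{\Lambda,S}/Z^+_\Lambda.$$

Here $Z_{\Lambda,S}$ is the partition function without the bonds meeting $S$, and $\kappa(S)\ge0$ does not depend on the boundary condition.

Switching those bonds on continuously and using Ginibre's inequality gives $Z^+_{\Lambda,S}/Z^+_\Lambda\le Z^0_{\Lambda,S}/Z^0_\Lambda$. The sum is therefore at most $F^0_\Lambda(\alpha)$. Hence $D(\alpha)\le\sigma_R\tau^R\to0$. Since $F^0(\delta_0)=F^0(2\delta_0)=0$, all claims follow. ∎

*Proof of Theorem 1.* Recall that $b/A=1/r$. The conditions $b<A^2$, $A>1/r$ and $k_BT<J_1^2/2J_2$ are equivalent. Part (a) follows from Propositions 1 and 3 and Lemmas 1 and 3, because a differentiable convex function is continuously differentiable.

If $r>\mu$, Proposition 4 applies for $A<1/\mu$. This range and the range $A>1/r$ together cover all temperatures. The function $m$ is then continuous and monotone, zero at high temperature and positive at low temperature. The bounds $m^4\le q\le m^2$ show that $q$ has the same zero set. ∎

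### Lower exchange ratios

Some restriction on the ratio is needed in Theorem 1(b), as the following application of Ref. [12] shows.

**Theorem 2.** *Fix $2/5\le r<1$. On $\mathbb Z^d$ with $d$ sufficiently large, there is a temperature at which $(m,q)$ is discontinuous and the latent heat is positive.*

*Proof.* Put $t=2db$ and define

$$\Gamma(h,k)=\ln\int e^{h\cos\theta+k\cos2\theta}\frac{d\theta}{2\pi},$$

$$\Psi_t(x,y)=\sup_{h,k}\{hx+ky-\Gamma(h,k)\}-t\Big(rx^2+\frac{y^2}2\Big).$$

The interaction is $t/2d$ times the scalar product of the four-component spins $(\sqrt{2r}\,u_x,u_x^2)$, and $\Psi_t$ is their mean-field free energy at real magnetizations.

The main theorem of Ref. [12] applies to such interactions. It implies that any extreme point of the set of magnetizations of translation-invariant Gibbs states minimizes the mean-field free energy up to an error $\epsilon_d$. This error tends to zero as $d\to\infty$, uniformly for bounded $t$. Every Gibbs state obeys $|\nu(u_0)|\le m$ and $|\nu(u_0^2)|\le q$ [15], so the aligned state gives an extreme point. Thus

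$$\Psi_t(m,q)\le\inf\Psi_t+\epsilon_d.\tag{9}$$

Near the origin, $\Psi_t=(1-rt)x^2+(1-t/2)y^2$ up to cubic terms. The quadratic part is positive definite for $t<t_0=\min(2,1/r)$. Evaluating $\Psi_t$ at $\nabla\Gamma(h,k)$ and completing squares gives

$$\inf\Psi_t\le\frac{h^2}{4rt}+\frac{k^2}{2t}-\Gamma(h,k).$$

At $t=t_0$ the right side can be made negative.

- For $1/2\le r<1$, take $k=h^2/4$. Then $\Gamma=h^2/4+h^4/32+O(h^6)$, and the right side is $(r-1)h^4/32+O(h^6)$.
- For $2/5\le r\le1/2$, take $h=k=1$. The first two terms sum to at most $9/16$. In terms of modified Bessel functions, $e^{\Gamma(1,1)}\ge I_0(1)^2+2I_1(1)I_2(1)>1.756>e^{9/16}$.

Hence there are $t_1<t_0$ and $c>0$ with $\inf\Psi_t\le-2c$ for $t\in[t_1,t_0]$. Choose a small disc about the origin on which $\Psi_{t_0}\ge-c$, and on whose boundary $\Psi_{t_1}\ge c'>0$. Take $d$ so large that $\epsilon_d<\min(c,c')$.

Since $\Psi_t$ decreases in $t$ and vanishes at the origin, (9) keeps $(m,q)$ off the boundary circle for all $t\le t_0$. It also puts $(m,q)$ outside the disc at $t_0$. But $(m,q)\to(0,0)$ as $t\to0$, so there is a discontinuity. By Proposition 1, the pressure is not differentiable there. ∎

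The results are collected in Table I.

*Table I. Proved order of the transition.*

| Lattice | $J_1/J_2$ | Transition |
|---|---|---|
| Stacked triangular | $\ge7$ | single, second order |
| Simple cubic | $\ge5$ | single, second order |
| $\mathbb Z^d$, $d\ge3$ | $\ge2d-1$ | single, second order |
| $\mathbb Z^d$, $d\ge d_0(J_1/J_2)$ | $[2/5,\,1)$ | a first-order transition occurs |

## 4. Discussion and conclusions

We have proved that the planar bilinear-biquadratic ferromagnet in three dimensions has a line of second-order transitions at which dipoles and quadrupoles order together. On the STL this turns the conclusion of Ref. [2] for dominant bilinear exchange into a theorem for all $J_1/J_2\ge7$. For an arbitrary ratio, first-order transitions are excluded below $k_BT=J_1^2/2J_2$.

The numerical criterion used in Ref. [2] follows as well. When the pressure is differentiable, the exponential Chebyshev inequality shows that the energy per site of periodic samples converges in probability, along any convergent sequence of temperatures with positive limit. The limit is a nonzero constant. For $J_1/J_2>\mu$, the cumulant $1-\langle E^4\rangle/3\langle E^2\rangle^2$ therefore tends exactly to $2/3$, including at its minimum near $T_c$.

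The threshold $\mu$ is sufficient and is not expected to be optimal. It lies well above the simulated tricritical ratio $0.55$, and our results do not decide the order of the three-dimensional transitions for $J_1/J_2\le1$. Nor do they give critical indices. The limitation comes from requiring each single bond weight to be admissible. A natural next step is to require this only of blocks of bonds, which may extend the proof to smaller ratios.
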